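\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\eorb{e_{\mathrm{orb}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Num}{Num}

\begin{document}
\title{$\Q$-homology projective planes with four singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar, Hwang and Keum constructed rational $\Q$-homology projective planes with ample canonical class and up to three cyclic quotient singularities. Four singularities were conjectured to be impossible. We disprove this conjecture, and we show that it fails only in a bounded family. More precisely, for $\Q$-homology projective planes with quotient singularities and ample canonical class, we prove that:
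\begin{itemize}
\item[(a)] There is a rational one with singularities $A_1+A_2+A_5+\frac17(1,2)$, and a rational one with singularities $2A_1+A_3+\frac1{25}(1,16)$.
\item[(b)] The rational ones with four singularities form a bounded family.
\item[(c)] The nonrational ones with four singularities are unbounded. Outside a bounded family, they all come from Enriques surfaces by one explicit construction.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

All varieties are complex. A \emph{$\Q$-homology projective plane} ($\Q$HPP) will be a normal projective surface $S$ with quotient singularities and $b_2(S)=1$. Its canonical class is ample, anti-ample, or numerically trivial. By work of Belousov \cite{Be09} and Hwang--Keum \cite{HK11}, it has at most four singular points, unless its minimal resolution is an Enriques surface. The anti-ample case with four singular points is classified in \cite{BH24}. This paper is about the ample case.

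The first rational $\Q$HPP with ample canonical class are due to Koll\'ar \cite{Ko08}, and they have two cyclic singularities. Hwang and Keum \cite{HK12} found infinite series with one, two, and three cyclic singularities. They remarked that a rational example with four seemed impossible, or very difficult, to construct. Urz\'ua and Y\'a\~nez \cite{UY16} identified Koll\'ar's examples with Hwang--Keum surfaces, and recorded the impossibility of four singularities as a conjecture. It is a question about rational surfaces: the quotients of fake projective planes by groups of order $9$ and $21$ have ample canonical class and four cyclic singularities, but they are not rational \cite{Ke08}.

One motivation was Koll\'ar's algebraic Montgomery--Yang problem, which would follow from the conjecture (see \cite[\S1]{HK12}). Jo, Park and Park \cite{JPP26} recently solved that problem. They proved that a $\Q$HPP with cyclic singularities has at most three of them if its smooth locus $S^0$ satisfies $H_1(S^0,\Z)=0$. In Section \ref{s3} we show that the conjecture itself is false.

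\begin{theorem}\label{main1}
There are rational $\Q$-homology projective planes $S$ with ample canonical class and exactly four singular points, of types
\begin{itemize}
\item[(a)] $A_1+A_2+A_5+\frac17(1,2)$, with $K_S^2=\frac17$;
\item[(b)] $2A_1+A_3+\frac1{25}(1,16)$, with $K_S^2=\frac4{25}$.
\end{itemize}
\end{theorem}

Both surfaces come from special curves in $|-3K|$ on singular del Pezzo surfaces of degree one. The equations can be checked by hand. The second surface has $H_1(S^0,\Z)=\Z/2$ (Remark \ref{homology}), so the hypothesis of \cite{JPP26} is sharp even for rational surfaces with ample canonical class.

We then ask whether four singularities occur in infinite series, as one, two, and three do. In Section \ref{s4} we blow up an Enriques surface with a configuration $3A_1+2A_3$ along a cycle of four rational curves, and contract. We call the resulting $\Q$HPP \emph{of Enriques type} (Definition \ref{enriques}). Sections \ref{s5} and \ref{s6} show that there is no other source of infinite series, even if noncyclic singularities are allowed.

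\begin{theorem}\label{main2}
Consider $\Q$-homology projective planes with ample canonical class and four singular points.
\begin{itemize}
\item[(a)] Those which are not of Enriques type form a bounded family.
\item[(b)] Those of Enriques type with only cyclic singularities have singularities and volume
$$2A_1+A_3+\frac{1}{8n^2-4n+1}(1,4n^2),\qquad K^2=\frac{4(n-1)^2}{8n^2-4n+1}$$
for some $n\geq2$, and every $n\geq 2$ occurs.
\end{itemize}
\end{theorem}

Surfaces of Enriques type are not rational, so we get a corrected form of the conjecture.

\begin{corollary}\label{main3}
Outside a bounded family, every rational $\Q$HPP with ample canonical class has at most three singular points. In particular, only finitely many collections of four singularities occur on such surfaces.
\end{corollary}

We do not determine this finite list. The proof of Theorem \ref{main2} starts from Alexeev's boundedness theorems. They give a $(-1)$-curve that closes a long exceptional chain into a cycle. Contracting this cycle in a different way produces a second $\Q$HPP. If it has five singular points, we obtain the Enriques surface from \cite{HK11}. If it has four, we reach a contradiction by means of lattices and extremal elliptic fibrations.

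\section{Minimal resolutions and the orbifold inequality}\label{s2}

We write $\#C$ for the number of irreducible components of a curve $C$, and snc for simple normal crossings. A curve and its strict transforms share the same name.

Let $S$ be a $\Q$HPP, let $\pi\colon Y\to S$ be its minimal resolution, and let $D$ be the reduced exceptional divisor. Then $p_g(Y)=q(Y)=0$ and $\#D=\rho(Y)-1$; see \cite{Ko08}. Conversely, suppose that $\rho(Y)-1$ curves on a smooth projective surface $Y$ with $p_g=q=0$ form resolution graphs of quotient singularities. Then they contract to a $\Q$HPP by Artin's criterion.

A connected component of $D$ is either a chain or a fork. The chain $[b_1,\ldots,b_s]$, with self-intersections $-b_j\leq-2$, resolves $\frac1m(1,a)$, where $m/a$ is the Hirzebruch--Jung continued fraction of the $b_j$. Its determinant $m$ is at least $s+1$. A fork has three arms, with determinants $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

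Write $\pi^*K_S=K_Y+\Delta$. The coefficients of $\Delta$ lie in $[0,1)$. They vanish over Du Val points and are positive over the other singular points. By Noether's formula and the projection formula,
\begin{equation}\label{basic}
K_S^2=10-\rho(Y)+\Delta\cdot K_Y,\qquad \pi^*K_S\cdot E=\Delta\cdot E-1
\end{equation}
for any $(-1)$-curve $E\subset Y$. As $\rho(S)=1$, the class $K_S$ is ample if and only if $\Delta\cdot E>1$. In that case $D\cdot E\geq2$.

The \emph{order} $r_p$ of a quotient singularity $p$ is the order of its local fundamental group. For a surface $U$ with quotient singularities, put $\eorb(U)=e(U\setminus\operatorname{Sing}U)+\sum_p1/r_p$. The following three known theorems are used only for Theorem \ref{main2} and Corollary \ref{main3}.

\begin{theorem}[\cite{KNS89,La03}]\label{bmy}
Let $(X,B)$ be a projective log canonical surface pair, where $B$ is reduced (possibly zero) and $X\setminus B$ has quotient singularities. If $K_X+B$ is nef and big, then $(K_X+B)^2\leq3\eorb(X\setminus B)$.
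\end{theorem}

\begin{theorem}[{\cite[Thm.~1.1]{Be09}, \cite[Thm.~1.1]{HK11}}]\label{five}
A $\Q$HPP with at least five singular points has singularities $3A_1+2A_3$, and its minimal resolution is an Enriques surface.
\end{theorem}

\begin{theorem}\label{alexeev}
\mbox{}
\begin{itemize}
\item[(1)] \textup{(\cite{AM04}, \cite[Lemma 7.3]{HMX14})} There is a rational number $0<\beta<1$ with the following property. If $D$ is a reduced snc divisor on a smooth projective surface $Y$ and $K_Y+D$ is big, then $K_Y+\beta D$ is big.
\item[(2)] \textup{(\cite[Thm.~7.7]{Al94})} Fix $\eta,v>0$. Consider projective surface pairs $(W,\beta B)$, with $B$ reduced or zero, such that all log discrepancies are at least $\eta$, and $K_W+\beta B$ is nef and big with square at most $v$. Then the couples $(W,B)$ form a bounded family.
\end{itemize}
\end{theorem}

If $S$ has four singular points, then $e(Y\setminus D)=-1$. So if $K_S$ is also ample, Theorem \ref{bmy} gives $K_S^2\leq3$. The next lemma uses an argument which is standard for $\Q$-acyclic surfaces; compare \cite[\S3]{Pa11}.

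\begin{lemma}\label{loop}
Assume that $K_S$ is ample and $S$ has four singular points. Let $E\subset Y$ be a $(-1)$-curve such that $D+E$ is snc and $D\cdot E=2$. Then $E$ meets only one connected component of $D$, and so it lies on a cycle of $D+E$. The orders $r_1,r_2,r_3$ of the other three singular points satisfy
$$\eorb(S\setminus\pi(E))=\frac1{r_1}+\frac1{r_2}+\frac1{r_3}-1>0.$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the connected component of $D+E$ containing $E$, and let $Y\to U$ contract the other ones. The pair $(U,\Sigma)$ is log canonical. The divisor $K_U+\Sigma$ is the pull-back of $K_S$ plus an effective divisor supported on $\Sigma$. Hence it is big, and its minimal model program contracts only components of $\Sigma$.

The curve $\Sigma$ is connected and supports the pull-back of an ample divisor, so it is not entirely contracted. Thus the complement of the boundary in the minimal model is still $S\setminus\pi(E)$. Since $E\setminus D\simeq\C^*$, Theorem \ref{bmy} gives
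$$0<\eorb(S\setminus\pi(E))=-1+\sum_{p\notin\pi(E)}\frac1{r_p}.$$
Each term of the sum is at most $\frac12$, so there are three terms.
\end{proof}

\section{Rational surfaces with four singularities}\label{s3}

Give $s,t,x,y$ the weights $1,1,2,3$. Let $h(s,t,x)$ and $g(s,t,x)$ be weighted forms of degrees $3$ and $6$, with $g$ monic in $x$, and let $\lambda\neq0$. We define
$$f:=h^2+\lambda g,\qquad X:=(y^2=f)\subset\P(1,1,2,3),\qquad\Gamma:=(y=h)\subset X.$$
Suppose that the branch curve $(f=0)\subset\P(1,1,2)$ has only simple singularities. Then $X$ is a del Pezzo surface of degree $1$, with $-K_X=\O(1)$ and Du Val singularities of the same types. Its minimal resolution $\tilde X$ is rational and has Picard number $9$.

The curve $\Gamma\in|-3K_X|$ is isomorphic to $(g=0)\subset\P(1,1,2)$. Since $\Gamma$ is Cartier, $X$ is smooth at each smooth point of $\Gamma$.

In both examples $\Gamma$ has a triple point $p$ at $(s:t:x)=(0:1:0)$, and $h(p)\neq0$. So $X$ is smooth at $p$, with local coordinates $s,x$. We blow up $p$ using $x=sz$, and call the exceptional curve $C=(s=0)$. We will verify the following condition.
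\begin{itemize}
\item[$(*)$] The strict transform of $\Gamma$ meets $C$ at exactly two points. At one of them it is smooth and transversal to $C$. At the other it has a node, with both branches transversal to $C$.
\end{itemize}
Let $Y\to\tilde X$ be the blow-up of $p$ followed by the blow-up of this node, and let $E$ be the second exceptional curve. Then $Y$ is rational, and on $Y$ we have
\begin{equation}\label{config}
\rho(Y)=11,\qquad C^2=-2,\qquad C\cdot\Gamma=1,\qquad E\cdot C=1,\qquad E\cdot\Gamma=2.
\end{equation}
To obtain a $\Q$HPP we need ten curves to contract.

\subsection{The surface with $K^2=1/7$}

\begin{proof}[Proof of Theorem \ref{main1}(a)]
Take $\lambda=49$ and
\begin{align*}
g&=x(x-s^2)(x-2st)-s^6,\\
h&=(11t-10s)x+4t^3-18st^2+16s^2t+3s^3.
\end{align*}
Put $u=x+t^2-2st-s^2$, $a=13t^2+12st-99s^2$, and $b=(t-3s)^3(t+s)$. Then
\begin{equation}\label{id1}
f=u\,(49u^2-2au-7b),\qquad a^2+343b=4(4t-3s)^3(2t-5s).
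\end{equation}
Indeed, for $s=1$ both sides of the first identity expand to
\begin{multline*}
49x^3+(121t^2-318t+51)x^2+(88t^4-476t^3+712t^2-156t-60)x\\
+16t^6-144t^5+452t^4-552t^3+148t^2+96t-40,
\end{multline*}
and both sides of the second expand to $512t^4-2432t^3+3744t^2-2376t+540$.

So the branch curve is the union of the smooth curve $u=0$ and the curve $(49u-a)^2=a^2+343b$. By \eqref{id1}, the only singular point of the latter is an ordinary cusp over $4t=3s$. The two curves meet where $u=b=0$. This happens at two points other than the cusp, with multiplicities $1$ and $3$. Therefore $X$ has singularities $A_1+A_2+A_5$.

The only point of $\Gamma$ with $s=0$ is $p$. In the chart $s=1$ the curve is $x(x-1)(x-2t)=1$, which $x$ maps isomorphically onto $\C\setminus\{0,1\}$. Thus $\Gamma$ is irreducible, rational, and disjoint from $\operatorname{Sing}X$. We have
$$s^{-3}g(s,1,sz)=z(z-s)(z-2)-s^3.$$
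This curve meets $C$ transversally at $z=2$. At the origin it has a node with tangents $z=0$ and $z=s$. So $(*)$ holds.

On $Y$, the curve $\Gamma$ is smooth and rational, with $\Gamma^2=9-3^2-2^2=-4$. Hence $\Gamma+C$ is the chain $[4,2]$, which resolves $\frac17(1,2)$. It is disjoint from the eight curves over $\operatorname{Sing}X$. Contracting these ten curves gives a rational $\Q$HPP $S$ with the required singularities. Here $\Delta=\frac47\Gamma+\frac27C$, so \eqref{basic} and \eqref{config} give
$$\pi^*K_S\cdot E=\frac87+\frac27-1=\frac37>0,\qquad K_S^2=-1+\frac87=\frac17.$$
In particular $K_S$ is ample.
\end{proof}

\subsection{The surface with $K^2=4/25$}

\begin{proof}[Proof of Theorem \ref{main1}(b)]
Let $i=\sqrt{-1}$, $l=s-(1+2i)t$, and $m=t(2s+(2-i)t)$. Take $\lambda=8$ and
\begin{align*}
g&=x\bigl(x^2+(2-i)s(s+t)x-(1+2i)s^3t\bigr),\\
h&=lm+\bigl((1+4i)s-(1-6i)t\bigr)x.
\end{align*}
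Then
\begin{equation}\label{id2}
f=(8x+l^2)\bigl((x-m)^2-4it^2x\bigr),
\end{equation}
because for $t=1$ both sides expand to
\begin{multline*}
8x^3+\bigl(s^2-(34+4i)s-35-12i\bigr)x^2\\
+\bigl(-4s^3+(36+14i)s^2+(76-28i)s+44-42i\bigr)x+l^2m^2.
\end{multline*}
The second factor of \eqref{id2} equals $(x-m-2it^2)^2-8it^3(s+t)$. So it defines a curve whose only singular point is an ordinary cusp at $t=x=0$. The restriction of this factor to the smooth curve $8x+l^2=0$ is
$$\tfrac1{64}(s+5t)^2\bigl(s^2+(18-8i)st+(1-8i)t^2\bigr).$$
It has one double root and two simple roots, all with $t\neq0$. Therefore $X$ has singularities $2A_1+A_3+A_2$, and the $A_2$ point is $o=(1:0:0:0)$.

Write $\Gamma=\Gamma_0+\Gamma_1$, where $\Gamma_1\simeq\P^1$ is the component with $x=0$. We have $-K_X\cdot\Gamma_1=1$ and $-K_X\cdot\Gamma_0=2$. The curve $\Gamma_0\setminus\{p\}$ lies in the chart $s=1$, with equation
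$$(2-i)(x-i)t=-x(x+2-i),$$
so it is isomorphic to $\C\setminus\{i\}$. The two components meet only at $p$ and $o$. Hence $\Gamma$ avoids the points $2A_1+A_3$.

In the coordinates $(t,x,y)$ at $o$, the tangent cone of $X$ is the pair of planes $y=\pm(x-2t)$. The linear part of $h$ is $2t+(1+4i)x$. So $\Gamma_0$ and $\Gamma_1$ have tangent vectors $(1,i,i-2)$ and $(1,0,2)$. These lie in different planes and off their common line. The blow-up of $o$ is the minimal resolution of the $A_2$ point. Thus $\Gamma_0$ and $\Gamma_1$ meet its exceptional chain $N_0+N_1$ transversally, at opposite ends.

At $p$ we have
$$s^{-3}g(s,1,sz)=z\bigl(z^2+(2-i)(1+s)z-(1+2i)s\bigr).$$
The origin is a node, with branches $\Gamma_1$ and $\Gamma_0$ tangent to $z=0$ and $z=is$. The curve $\Gamma_0$ also meets $C$ transversally at $z=i-2$. So $(*)$ holds.

On $Y$, both components are smooth and rational, with $K_Y\cdot\Gamma_0=-2+2+1=1$ and $K_Y\cdot\Gamma_1=-1+1+1=1$. They are therefore $(-3)$-curves, and
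$$C+\Gamma_0+N_0+N_1+\Gamma_1$$
is the chain $[2,3,2,2,3]$, which resolves $\frac1{25}(1,16)$. We contract it together with the five curves over $2A_1+A_3$, and obtain a rational $\Q$HPP $S$. Here
$$\Delta=\tfrac1{25}(8C+16\Gamma_0+15N_0+14N_1+13\Gamma_1),$$
and $E$ meets each of $C,\Gamma_0,\Gamma_1$ once. Hence $\pi^*K_S\cdot E=\frac{12}{25}>0$ and $K_S^2=-1+\frac{29}{25}=\frac4{25}$.
\end{proof}

\begin{remark}
After the first blow-up, the pencil $y-h=\mu s^3$ is an elliptic fibration with a triple fiber. The curve $C$ is a $3$-section through a node of another fiber. This resembles the order $21$ quotients in \cite{Ke08}, whose resolutions are elliptic surfaces with a double and a triple fiber. In our examples the blown-up node takes the place of the double fiber.
\end{remark}

\begin{remark}\label{homology}
The group $H_1(S^0,\Z)$ is $\Z/6$ in (a) and $\Z/2$ in (b). To see this, let $L\subset\operatorname{Pic}Y$ be spanned by the components of $D$, and let $\bar L$ be its primitive closure. Since $Y$ is simply connected, $H_1(S^0,\Z)$ is dual to $\bar L/L$. If $H$ generates $L^\perp$, then $\bar L$ has cyclic discriminant group of order $H^2$. Hence
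$$[\bar L:L]^2\,(K_Y\cdot H)^2=|\det L|\,K_S^2.$$
So $[\bar L:L]$ divides $6$ in (a) and $8$ in (b). Cyclicity forces it to be divisible by $6$ in (a) and by $2$ in (b). In (b), the group $\bar L/L$ then comes from an overlattice of $2A_1+A_3$, which is even because it is orthogonal to $K_Y$. The only proper even overlattice is $D_5$, of index $2$.
\end{remark}

\section{Surfaces of Enriques type}\label{s4}

Let $V$ be an Enriques surface containing the following $(-2)$-curves:
\begin{itemize}
\item a cycle $Z$ of four curves;
\item a curve $T$ with $T\cdot Z=1$;
\item a configuration $R$ of type $2A_1+A_3$, disjoint from $Z+T$.
\end{itemize}
Let $B$ be the component of $Z$ that meets $T$. Then $R+T+(Z-B)$ has type $3A_1+2A_3$.

Such a $V$ exists. Kond\=o's surface of type III has an elliptic fibration with two double fibers of type $I_4$ and two fibers of type $I_2$, and a smooth rational $2$-section which meets only one component of each fiber; see \cite[Example III]{Kon86} and \cite{HK11}. Take this $2$-section as $T$, and the support of one double fiber as $Z$. Take as $R$ the components of the other three fibers that miss $T$.

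\begin{definition}\label{enriques}
Let $Y\to V$ be a sequence of blow-ups at nodes of $Z$ and of its successive total transforms, with exactly one exceptional $(-1)$-curve $E$. Let $D$ be the reduced total transform of $R+T+Z$, with $E$ removed. A $\Q$HPP is \emph{of Enriques type} if its minimal resolution and exceptional divisor form such a pair $(Y,D)$.
\end{definition}

Such a surface $S$ has four singular points. Since $K_V\equiv0$, the class $K_S$ is numerically a positive multiple of $\pi(E)$, and so it is ample.

\begin{proof}[Proof of Theorem \ref{main2}(b)]
On $Y$, the curve $B$ meets $T$ and two curves of the cycle. So $D$ is a union of chains if and only if one of these two curves is $E$. This means that all centers lie on $B$, over one node of $Z$. If there are $n-1\geq1$ blow-ups, then $D-R$ is the chain
$$[2,n+1,2,2,3,\underbrace{2,\ldots,2}_{n-2}]=\frac{m}{4n^2},\qquad m:=8n^2-4n+1.$$
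For every $n\geq2$ we have $\#D=n+8=\rho(Y)-1$, so $D$ does contract to a $\Q$HPP. The coefficients of $\Delta$ at the second and fifth curves of the chain are $1-\frac{4n+1}m$ and $1-\frac{7n-2}m$. Then \eqref{basic} gives $K_S^2=4(n-1)^2/m$.
\end{proof}

\section{Long chains in the minimal resolution}\label{s5}

\textbf{From here on, $S$ is a $\Q$HPP with ample canonical class and four singular points.} We keep the notation of Section \ref{s2}.

\begin{lemma}\label{rho}
For each $N$, the surfaces $S$ with $\rho(Y)\leq N$ have finitely many types of singularities and form a bounded family.
\end{lemma}

\begin{proof}
A component of $D$ with self-intersection $-b$ has coefficient at least $1-2/b$ in $\Delta$. By \eqref{basic} and $K_S^2\leq3$, we get $(b-2)^2/b\leq\Delta\cdot K_Y\leq N-7$. As $\#D<N$, there are finitely many possible graphs. So the log discrepancies are bounded away from zero, and Theorem \ref{alexeev}(2) applies with $B=0$.
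\end{proof}

When $\rho(Y)$ is large, we compare $Y$ with a bounded model obtained by lowering the coefficients of $D$. This idea comes from Alexeev's work on volumes \cite{Al94}.

\begin{proposition}\label{long}
There is a constant $N$ with the following property. If $\rho(Y)>N$, then $Y$ contains a $(-1)$-curve $E$ such that $D+E$ is snc and $D\cdot E=2$. Moreover, $E$ starts a chain $E+D_1+\cdots+D_5$, where each $D_j$ is a component of $D$ that meets the rest of $D+E$ at exactly two points.
\end{proposition}

\begin{proof}
The divisor $K_Y+D$ is big, with volume $K_S^2\leq3$. Take $\beta$ from Theorem \ref{alexeev}(1), and let $Y\to W$ be a minimal model of $(Y,\beta D)$. Let $D_W$ be the push-forward of $D$. Then $K_W+\beta D_W$ is nef and big, its square is at most $3$, and the log discrepancies of the pair are at least $1-\beta$. So $(W,D_W)$ lies in a bounded family.

On any surface over $W$, write $\Sigma$ for the union of the strict transform of $D_W$ and all exceptional curves. On $Y$ we have $D\subset\Sigma$. By boundedness, there is a resolution $Y_1\to W$ on which $\Sigma$ is snc, with $\rho(Y_1)\leq N_0$ and $\#\Sigma\leq N_0$. The constant $N_0$ does not depend on $S$.

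Both $Y$ and $Y_1$ are obtained from the minimal resolution of $W$ by blowing up points, possibly infinitely near. Let $Y'$ be the blow-up of the points common to both, and let $\varphi\colon Y\to Y'$ be the induced morphism. The morphism $Y_1\to Y'$ is an isomorphism near each point blown up by $\varphi$, so $\Sigma$ is snc there. The number of $\varphi$-exceptional curves outside $D$ is
$$\rho(Y)-\rho(Y')-(\#D-\#\varphi_*D)=1-\rho(Y')+\#\varphi_*D\leq N_0.$$
Each connected component of the exceptional locus of $\varphi$ contains a $(-1)$-curve, and $D$ contains none. So there are at most $N_0$ connected components.

Let $E$ be any $\varphi$-exceptional $(-1)$-curve. It is the blow-up of a point where $\Sigma$ is snc, so it meets the rest of $\Sigma$ transversally at two points at most. Since $D\cdot E\geq2$, we conclude that $D+E$ is snc and $D\cdot E=2$. By Lemma \ref{loop}, the curve $E$ lies on a cycle of $D+E$.

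It follows that every blow-up in $\varphi$ is centered at a node of $\Sigma$. Otherwise, the curves over that center would form a tree meeting the rest of $\Sigma$ at most once. A $(-1)$-curve in this tree would lie on no cycle.

Thus each connected component of the exceptional locus of $\varphi$ is a chain, whose members meet the rest of $\Sigma$ at exactly two points. If $E$ is a $(-1)$-curve in such a chain, then the cycle of $D+E$ through $E$ contains the whole chain. So all its other members lie in $D$. Put $N=10N_0$. If $\rho(Y)>N$, then one of the chains has at least ten members, and at least five of them lie on one side of $E$.
\end{proof}

\section{Surfaces with long chains are of Enriques type}\label{s6}

By Lemma \ref{rho} and Proposition \ref{long}, Theorem \ref{main2}(a) is a consequence of the next statement, whose proof occupies this section.

\begin{theorem}\label{structure}
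If $Y$ contains a curve $E$ as in Proposition \ref{long}, then $S$ is of Enriques type.
\end{theorem}

Let $D'$ be the connected component of $D$ that meets $E$. Let $R=R_1+R_2+R_3$ be the other three, with orders $r_1\leq r_2\leq r_3$. By Lemma \ref{loop},
\begin{equation}\label{eps}
\varepsilon:=\eorb(S\setminus\pi(E))=\frac1{r_1}+\frac1{r_2}+\frac1{r_3}-1>0.
\end{equation}
Let $Z$ be the unique cycle in $D'+E$, and put $T=D'+E-Z$.

\begin{lemma}\label{shape}
The curve $T$ is nonempty and meets only one component $B$ of $Z$. The chain $Z-B$ is negative definite, and one of the following holds.
\begin{itemize}
\item[(i)] $T$ is a chain $T_1+\cdots+T_l$, and $B\cdot T=B\cdot T_1=1$.
\item[(ii)] $T$ is a chain $T_1+\cdots+T_l$ together with two $(-2)$-curves attached to $T_l$, and $B\cdot T=B\cdot T_1=1$.
\item[(iii)] $T$ consists of two disjoint $(-2)$-curves.
\end{itemize}
\end{lemma}

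\begin{proof}
Let $Q\subset Z$ be a connected curve whose components each meet the rest of $D+E$ at exactly two points. Then $K_Y+D+E$ has degree zero on each of them. If $Q$ were not negative definite, it would support a nonzero nef $\mathbb R$-divisor, by the Perron--Frobenius theorem. A big divisor has positive degree on such a divisor. So $Q$ is negative definite.

If $T$ were empty, we could take $Q=Z$. Then the $\rho(Y)$ components of $D+E$ would have negative definite intersection matrix, which is impossible.

The curve $D_1$ is an end of $D'$. If $D'$ is a chain, we get (i), where $B$ is the other component that meets $E$. Suppose that $D'$ is a fork. Its arm containing $D_1,\ldots,D_5$ has determinant at least $6$, so the other two arms are single $(-2)$-curves. The second point of $E\cap D'$ lies on a short arm, on the long arm, or on the central curve. These cases give (i), (ii), and (iii), respectively. In every case we may take $Q=Z-B$.
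\end{proof}

We now contract $(-1)$-curves in $Z-B$ and in its successive images, until none is left. Let $Y\to V$ be the resulting morphism. It is a sequence of blow-ups at nodes of the cycle, and it is an isomorphism near $R+T$. On $V$ the cycle is $B+Q$, where $Q$ is a possibly empty chain with self-intersections at most $-2$. If $Q$ is empty, then $B$ is a rational curve with one node.

The curve $R+T+Q$ has $\rho(V)-1$ components. It therefore contracts to a $\Q$HPP $X$, whose minimal resolution is $V$.

\begin{lemma}\label{lattice}
Assume that we are in case \textup{(i)} or \textup{(ii)}, and that $F:=B+Q$ has degree zero on each of its components. Then $\Lambda=F^\perp/\Z F$ is unimodular, where $F^\perp$ is taken in $\Num V$. The components of $R+Q+(T-T_1)$ span a sublattice $L\subset\Lambda$ of finite index. In particular $|\det L|$ is a square.
\end{lemma}

\begin{proof}
The lattice $\Num V$ is unimodular because $p_g(V)=0$. Since $F^2=0$ and $F\cdot T_1=1$, the lattice $\Lambda$ is unimodular of rank $\rho(V)-2$. The listed curves are orthogonal to $F$, there are $\rho(V)-2$ of them, and their intersection matrix is negative definite.
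\end{proof}

\subsection{Five singular points give the Enriques type}

\begin{proposition}\label{casefive}
If $X$ has at least five singular points, then $S$ is of Enriques type.
\end{proposition}

\begin{proof}
By Theorem \ref{five}, the surface $V$ is Enriques, and $R+T+Q$ has type $3A_1+2A_3$. In case (iii), the curve $R$ would have type $A_1+2A_3$, contradicting \eqref{eps}. So $T$ is connected and $Q$ is nonempty. Then $B+Q$ is a cycle of smooth rational curves on an Enriques surface. These are $(-2)$-curves, so Lemma \ref{lattice} applies.

If $T$ had type $A_3$, then $L$ would be $3A_1+A_2+A_3$ or $5A_1+A_3$. Their determinants $96$ and $128$ are not squares. So $T$ is a single curve, and $R+Q$ has type $2A_1+2A_3$. By \eqref{eps}, the type of $R$ is $2A_1+A_3$, and so $Q$ has type $A_3$. This is the configuration of Definition \ref{enriques}.
\end{proof}

\subsection{Four singular points are impossible}

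We assume from now on that $X$ has four singular points, and seek a contradiction. So $Q$ is empty, the curve $B\subset V$ is nodal, and we are in case (i) or (ii). Put $d=B^2$ on $V$.

The pair $(X,B)$ is log canonical by \cite[Thm.~4.15]{KM98}, and $X\setminus B\simeq S\setminus\pi(E)$. The divisor $K_X+B$ is the push-forward of the big divisor $K_Y+D+E$, so it is ample.

Let $V\to X'$ contract $R+(T-T_1)$, and let $C\subset X'$ be the image of $T_1$. Then $\rho(X')=2$, the curve $B$ lies in the smooth locus of $X'$, and $X'\to X$ contracts $C$. Write $K_V+\Delta'$ for the pull-back of $K_{X'}$, and set
\begin{equation}\label{tau}
\tau:=(K_{X'}+B)\cdot C=-T_1^2-1+\Delta'\cdot T_1\geq1.
\end{equation}
If $\tau=1$, then all components of $T$ are $(-2)$-curves.

In case (i) put $\delta=1/r$, where $r$ is the determinant of $T-T_1$, and $r=1$ if $T=T_1$. In case (ii) put $\delta=0$. In both cases $\delta\leq1/\#T$. In the pull-back of $K_{X'}+C$, the coefficients of the exceptional curves adjacent to $T_1$ add up to $1-\delta$. So adjunction gives $(K_{X'}+B+C)\cdot C=-\delta$, that is, $C^2=-(\tau+\delta)$.

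On $X$, the self-intersection of $B$ is $d+1/(\tau+\delta)$, and it must be positive. As $d$ is an integer and $\tau+\delta\geq1$, we get $d\geq0$.

\begin{proposition}\label{casezero}
The case $d=0$ does not occur.
\end{proposition}

\begin{proof}
Suppose that $d=0$. On $X'$ we have $(K_{X'}+B)\cdot B=B^2=0$. Since $\rho(X')=2$, the class $K_{X'}+B$ is proportional to $B$, and its square is zero. Hence $(K_X+B)^2=\tau^2/(\tau+\delta)$. By \eqref{tau} and Theorem \ref{bmy},
\begin{equation}\label{ineq}
\frac1{1+\delta}\leq\frac{\tau^2}{\tau+\delta}\leq3\varepsilon.
\end{equation}
Also $K_V^2=(K_V+B)^2=\Delta'^2\leq0$, so $\rho(V)\geq10$. Thus $\#R+\#T\geq9$.

We apply \eqref{ineq} three times. From $\delta\leq1$ we get $\varepsilon\geq\frac16$. So $(r_1,r_2,r_3)$ is $(2,3,3)$, or $(2,2,n)$ with $n\leq6$. Then $\#R\leq7$, so $\#T\geq2$ and $\delta\leq\frac12$. This gives $\varepsilon\geq\frac29$, and the orders are $(2,2,n)$ with $n\leq4$. Then $\#R\leq5$, so $\#T\geq4$ and $\delta\leq\frac14$. This gives $\varepsilon\geq\frac4{15}$. We conclude that
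$$(r_1,r_2,r_3)=(2,2,n),\qquad n\in\{2,3\},\qquad\#T\geq5.$$

Let $L\subset\Lambda$ be as in Lemma \ref{lattice}. The discriminant group of $L$ splits as $G=G_R\oplus G_T$, according to the curves $R$ and $T-T_1$. Here $G_R=(\Z/2)^2\oplus\Z/n$. The group $G_T$ is cyclic in case (i), and is generated by two elements in case (ii). Put $H=\Lambda/L\subset G$. Since $\Lambda$ is unimodular, $G/H$ is dual to $H$. Writing $\rk_2$ for the dimension of the $2$-torsion, we obtain $\rk_2G\leq2\rk_2H$.

We claim that $H\cap G_R$ has no element of order two. Such an element is represented by half the sum of $j$ disjoint $(-2)$-curves, with $1\leq j\leq3$. Its square $-j/2$ is an integer, so $j=2$. Since $K_V\cdot B=0$, a lift $v\in\Num V$ then satisfies $v^2=-1$ and $K_V\cdot v=0$. This contradicts $v^2\equiv K_V\cdot v\pmod2$.

Therefore $\rk_2H\leq\rk_2G_T$, and so $\rk_2G_R\leq\rk_2G_T\leq2$. This forces $n=3$ and case (ii). Now $\delta=0$ and $3\varepsilon=1$, so \eqref{ineq} gives $\tau=1$. Thus $T-T_1$ is a Du Val configuration of type $D_k$, whose determinant is $4$. Then $|\det L|=48$, which is not a square.
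\end{proof}

\begin{proposition}\label{casepos}
The case $d>0$ does not occur.
\end{proposition}

\begin{proof}
Suppose that $d>0$. We construct an elliptic fibration for which $R$ is vertical, and show that its fibers contain at most two of the $R_i$.

\smallskip
\emph{The fibration.} Since $H^1(V,K_V)=0$ and $\omega_B\simeq\O_B$, there is an effective divisor in $|K_V+B|$ disjoint from $B$. By \eqref{tau}, its image on $X'$ has a component $M$ with $M\cdot C>0$. As $M\cdot B=0$ and $B^2>0$, we have $M^2<0$.

Put $a=-d(C\cdot M)/M^2>0$. Intersecting with the basis $B,M$ shows that $B\equiv dC+aM$ on $X'$. Since $q(V)=0$, for some $k>0$ there is a rational function with divisor $k(B-dC-aM)$. Its only point of indeterminacy is $B\cap C$. Near that point it is a unit times $v^k/u^{kd}$, where $B=(v=0)$ and $C=(u=0)$.

Let $\hat V\to V$ consist of $d$ successive blow-ups on $B$ over this point, with exceptional curves $H_1,\ldots,H_d$. Write $H=H_d$. The function becomes a morphism, and we let $\psi\colon\hat V\to\P^1$ be its Stein factorization. The nodal curve $B$ is the support of a fiber, so $\psi$ is an elliptic fibration. The curve
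$$\Theta:=R+T+H_1+\cdots+H_{d-1}$$
is vertical. It is a disjoint union of snc trees of smooth rational curves with self-intersections at most $-2$, and $\#\Theta=\rho(\hat V)-2$. The connected curve $\Theta-R+M$ lies in a single fiber $F_0$. The $(-1)$-curve $H$ is horizontal. It meets $B$ once and $\Theta-R$ once, and it misses $R+M$.

Every fiber has a component outside $\Theta$. For $F_0$ we have $M$, and for the other fibers this holds because $R$ is negative definite. Hence
$$\rho(\hat V)\geq2+\sum_F(\#F-1)\geq2+\#\Theta=\rho(\hat V).$$
So each fiber has exactly one component outside $\Theta$, and the first inequality is an equality.

Since $p_g=q=0$, the Jacobian of $\psi$ is a rational elliptic surface. It has the same fiber types as the relatively minimal model of $\psi$, ignoring multiplicities \cite[Thm.~5.3.1]{CD89}. By the equality above it is extremal, and $B$ gives it a fiber of type $I_1$. By the classification in \cite{MP86}, its remaining singular fibers are either
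\begin{itemize}
\item three fibers of types $I_n$ with $n\geq1$, or
\item one fiber of type $I_n$ and one \emph{starred} fiber, of type $I_1^*$, $I_4^*$, $IV^*$, $III^*$ or $II^*$.
\end{itemize}
In particular, all fibers of $\psi$ have normal crossings.

\smallskip
\emph{The fibers other than $F_0$.} The canonical bundle formula gives
$$K_{\hat V}+B\equiv\sum_j\Bigl(1-\frac1{m_j}\Bigr)F+J.$$
Here $F$ is a general fiber, and the $m_j$ are the multiplicities of the multiple fibers not supported on $B$. The divisor $J$ is effective, and its support consists of all curves contracted in the relatively minimal model. Now $(K_{\hat V}+B)\cdot H=0$. So there are no such multiple fibers, and $H$ is disjoint from $J$.

The curve $H$ can meet a fiber $F\neq F_0$ only in its component outside $\Theta$. That component is therefore not in $J$, so $F$ contains no $(-1)$-curve. The $R_i$ contained in $F$ are the connected components left after removing it. Thus a smooth fiber contains no $R_i$, and a fiber of type $I_n$ contains at most one. If $H$ is a section, then the removed component has multiplicity one, and a starred fiber also contains at most one.

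\smallskip
\emph{The fiber $F_0$.} On $\hat V$ we have $T_1^2\leq-3$. So $F_0$ is not minimal, and $M$ is its only $(-1)$-curve. All components of $F_0$ are rational, so it lies over a singular fiber in the list above. Contracting $M$ leaves a fiber with normal crossings, so $M$ meets the rest of $F_0$ at two points at most. Removing $M$ thus leaves at most two connected components, and one of them contains $T$. So $F_0$ contains at most one $R_i$.

If $F_0$ lies over a starred fiber, then there is just one more singular fiber besides $B$, and it has type $I_n$. This accounts for at most two of the $R_i$, a contradiction.

If $F_0$ lies over a fiber of type $I_n$, then its cycle passes through $M$, because $\Theta$ has no cycles. So removing $M$ leaves a connected curve, and $F_0$ contains no $R_i$. The component of $F_0$ that meets $H$ is not in $J$, and $F_0$ is not multiple. This component therefore has multiplicity one, so $H$ is a section. There are at most two singular fibers besides $B$ and $F_0$, and each contains at most one $R_i$. This is again a contradiction.
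\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
The surface $X$ has at least four singular points, since $T$ is nonempty. By Propositions \ref{casezero} and \ref{casepos}, it does not have exactly four. So Proposition \ref{casefive} applies.
\end{proof}

This completes the proof of Theorem \ref{main2}. Corollary \ref{main3} follows, because Theorem \ref{five} excludes five or more singular points on a rational $\Q$HPP.

\end{document}
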